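\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\tr}{tr}

\title[Half-spin motives and Prym varieties]{The Hodge conjecture for half-spin motives via theta divisors of Prym varieties}
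\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The first cohomology of an abelian variety with definite quaternionic multiplication carries a quadratic form, and hence has two half-spin Hodge structures. Except in small rank, these are in general not built from abelian varieties. For the Prym variety of a general \'etale quaternionic cover of a curve of any genus $g\geq4$, we realize them on varieties $X$ and $Y$ of the smallest possible dimensions $g-1$ and $g-2$. Clifford multiplication is induced by a morphism of varieties. For a very general cover, we deduce the Hodge conjecture and the generalized Hodge conjecture for the intersection cohomology of all powers of $X$. The variety $X$ is a double cover of an abelian variety, its Hodge group is a form of $\Sp_{2g-2}\times\Spin_{4g-4}$, and its motive is not abelian.
\end{abstract}

\maketitle

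\section{Introduction}

A Hodge structure $V$ with a quadratic form has spin modules, which again carry Hodge decompositions. One may ask whether they occur in the cohomology of algebraic varieties, and whether Clifford multiplication by $V$ is then given by an algebraic cycle.

When $V$ is of K3-type, the Kuga--Satake construction answers the first question, and the second is the Kuga--Satake--Hodge conjecture. The known cases include those of Paranjape \cite{Par}, of Voisin \cite{Voi}, of Floccari and Fu \cite{FF}, and the six-dimensional family treated in the preprint \cite{OAI}. In all of these the spin group has small rank. In \cite{FF} the cycle is obtained by locating the Kuga--Satake variety inside a singular hyper-K\"ahler variety, and this gives a new proof of Markman's theorem \cite{Mar23} on Weil fourfolds with discriminant~$1$.

Hodge structures of weight one with orthogonal Hodge group come from abelian varieties with multiplication by a definite quaternion algebra. Their period domain is $\SO^*(2n)/\mathrm{U}(n)$. For $n=4$, triality identifies this situation with the previous one. For $n\geq5$, by the classification of Satake and Deligne \cite{Del}, the generic half-spin Hodge structures lie outside the tensor category generated by abelian varieties. The first question is then already a problem. It is an instance of the motivic lifting problem studied by Patrikis \cite{Pat}. For $n$ even, one half-spin module gives the variation of Calabi--Yau type that Gross \cite{Gro} attached to this tube domain and proposed to realize geometrically; see also \cite{FL}.

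We answer both questions for the quaternionic Prym varieties of van Geemen and Verra \cite{vGV}, which give every even $n\geq6$.

Let $C$ be a smooth projective complex curve of genus $g\geq4$, and let $\wt C\to C$ be a connected \'etale Galois cover whose group is the quaternion group $\{\pm1,\pm i,\pm j,\pm k\}$. We identify $\mu=\langle i\rangle$ with the group of fourth roots of unity in $\CC$. A subscript $\chi$ denotes the eigenspace on which each $\zeta\in\mu$ acts by $\zeta$. The space
\[
H=H^1(\wt C,\CC)_\chi
\]
has dimension $4g-4$ and carries a nondegenerate symmetric form $q$. The quaternionic Prym variety is the factor $A$ of the Jacobian of $\wt C$ with $H^1(A,\CC)=H\oplus\overline H$.

Put $C'=\wt C/\mu$. Let $\eta$ be the $2$-torsion line bundle defining the double cover $C'\to C$, and let $P$ be the Prym variety of this cover. The fibre $\Nm^{-1}(K_C\otimes\eta)\subset\Pic^{2g-2}(C')$ consists of two translates $P_0,P_1$ of $P$. The theta divisor of $C'$ cuts out a divisor $\Theta_r$ on $P_r$.

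\begin{theorem}\label{thm:clifford}
Assume that $(C,\eta)$ is general. For a suitable numbering of $P_0$ and $P_1$, there exist normal $\mu$-covers $X\to P_0$ and $Y\to\Theta_1$ and a generically finite morphism $\varphi\colon\wt C\times Y\to X$ with the following properties. Put
\[
S^+=IH^{g-1}(X,\CC)_\chi,\qquad S^-=IH^{g-2}(Y,\CC)_\chi .
\]
\begin{enumerate}[label=(\roman*)]
\item The maps $\frac14\varphi_*\colon H\otimes S^-\to S^+$ and $\varphi^*\colon S^+\to H\otimes S^-$ make $S^+\oplus S^-$ the irreducible Clifford module of $(H,q)$.
\item The Hodge numbers are $h^{p,g-1-p}(S^+)=\binom{2g-2}{2p}$ and $h^{p,g-2-p}(S^-)=\binom{2g-2}{2p+1}$.
\item The variety $X$ is a ramified double cover of an abelian variety isogenous to $P$, and $IH^\bullet(X,\CC)=H^\bullet(P,\CC)\oplus S^+\oplus\overline{S^+}$.
\end{enumerate}
\end{theorem}

As the cover varies, the spaces $S^+$ thus realize Gross's variation along the locus of quaternionic Prym varieties.

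We call the cover \emph{Hodge generic} if the Hodge group of $\wt C$ acts on $H$ through the full group $\SO(H)$ and on $H^1(P,\CC)$ through the full symplectic group. Very general covers have this property (Remark~\ref{rmk:generic}). Let $\wt X$ be a resolution of $X$.

\begin{theorem}\label{thm:hodge}
Assume in addition that the cover is Hodge generic. Then:
\begin{enumerate}[label=(\roman*)]
\item $IH^\bullet(X,\QQ)$ is the image of an algebraic projector on $H^\bullet(\wt X,\QQ)$, and the Hodge group of $IH^\bullet(A\times X,\QQ)$ is a form of $\Sp_{2g-2}\times\Spin_{4g-4}$;
\item for all $a,b\geq0$, every Hodge class in
\[
IH^\bullet(A^a\times X^b,\QQ)\subset H^\bullet(A^a\times\wt X^b,\QQ)
\]
is algebraic;
\item every sub-Hodge structure of $IH^k(A^a\times X^b,\QQ)$ of Hodge coniveau at least $c$ is supported on a closed subset of codimension $c$ in $A^a\times\wt X^b$;
\item $IH^{g-1}(X,\QQ)$ does not belong to the tensor category of Hodge structures generated by abelian varieties.
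\end{enumerate}
\end{theorem}

On $IH^\bullet(X)$ alone the factor $\Spin_{4g-4}$ acts through its half-spin quotient, so the description of the Hodge group in the abstract holds up to this central isogeny.

These results fall short of the main open problems around \cite{FF}. They give no new case of the Kuga--Satake--Hodge conjecture for K3 surfaces, and they do not reach the Weil sixfolds left open by \cite{Mar25}. Moreover the Prym locus depends on $3g-3$ parameters and does not fill the period domain. The gain is that Clifford multiplication is shown to be algebraic for spin groups of unbounded rank, on motives that are not abelian.

\subsection*{Ingredients of the proof}
The construction is suggested by automorphic forms. The period of a theta series along a torus is a square root of an $L$-value. In the geometric setting such a square root should be a spin module on the first cohomology of a local system. This expectation is due to Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}, and is close to Hitchin's proposal \cite{Hit}. Our cover $X$ is modelled on the restriction to a torus of Lysenko's theta sheaf \cite{Lys}. We use no result of these papers. The morphism $\varphi$ is a convolution with the Abel--Prym curve, in the spirit of Kr\"amer and Weissauer \cite{KW}. The auxiliary varieties of divisors are Beauville's special subvarieties \cite{Bea}, which also underlie Schoen's cycles \cite{Sch}.

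There are two main steps. First, the residue theorem shows that the off-diagonal part of the fibre square of $\varphi$ is symmetric in its two points of $\wt C$. Since classes of degree one anticommute, this symmetry is the Clifford relation. Second, we must separate $S^\pm$ from the cohomology of the exceptional divisors by an algebraic projector. We know little about the singularities of $X$ and $Y$, and we avoid them altogether. A product of sufficiently many Clifford operators changes the Hodge type by more than the exceptional classes allow, so it annihilates them.

\section{Preliminaries on quaternionic covers and spin modules}

Cohomology has complex coefficients unless stated otherwise. On any space with a Hodge decomposition, $h$ denotes the operator acting by $(r-s)/2$ on the part of type $(r,s)$. We put $n=2g-2$ and $d=g-2$.

Let $\iota$ be the involution of $C'$ over $C$. The $\mu$-torsor $\wt C\to C'$ is the locus $\{\ell^4=1\}$ in a line bundle $L$ of order $4$. Write $b$ for the automorphism $j$ of $\wt C$. It lifts $\iota$ and satisfies
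\[
b(\zeta\ell)=\zeta^{-1}b(\ell),\qquad b^2=-1.
\]
Hence $\ell\otimes b\ell\mapsto1$ defines an isomorphism $\beta\colon L\otimes\iota^*L\cong\cO_{C'}$. This isomorphism is anti-invariant under $\iota$, so $\Nm L=\eta$.

The form on $H$ is $q(u,v)=\int_{\wt C}u\cup b^*v$. It is nondegenerate by Poincar\'e duality, and it is symmetric because $b^2$ acts on $H$ by $-1$. The subspaces $H^{1,0}$ and $H^{0,1}$ are isotropic of dimension $n$. In particular $h$ defines an element $h_H\in\mathfrak{so}(H)$.

The irreducible Clifford module is $\Delta=\bigwedge^\bullet H^{1,0}=\Delta^{\mathrm{ev}}\oplus\Delta^{\mathrm{odd}}$, and $h_H$ acts on $\bigwedge^kH^{1,0}$ by $(k-g+1)/2$. The fundamental representations of $\Spin(H)$, and the largest eigenvalue of $h_H$ on each, are
\begin{equation}\label{eq:fund}
\textstyle\bigwedge^kH\ \ (1\leq k\leq n-2)\colon\ \frac k2,\qquad
\Delta^{\mathrm{ev}}\colon\ \frac{d+1}2,\qquad
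\Delta^{\mathrm{odd}}\colon\ \frac d2 .
\end{equation}
In each case the smallest eigenvalue is the opposite of the largest. On irreducible representations, both extreme eigenvalues are additive functions of the highest weight.

\begin{lemma}\label{lem:level}
Let $S=S^+\oplus S^-$ be a finite-dimensional $\ZZ/2$-graded Clifford module, on which $v\in H$ acts by $c_v$. Let $h_S$ be an even semisimple operator with $[h_S,c_v]=c_{h v}$.
\begin{enumerate}[label=(\roman*)]
\item If the eigenvalues of $h_S$ on $S^-$ lie in $[-d/2,d/2]$, then $S^+\cong(\Delta^{\mathrm{ev}})^{\oplus e}$ and $S^-\cong(\Delta^{\mathrm{odd}})^{\oplus e}$ for some $e\geq0$, and $h_S=h_H$.
\item If they lie in the open interval $(-d/2,d/2)$, then $S=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $h_S-h_H$ is even and commutes with the Clifford algebra. In particular $h_S$ commutes with $h_H$, so $h_S-h_H$ is semisimple. Thus $S$ is a sum of copies of $\Delta$, each with one of its two gradings, on each of which $h_S-h_H$ is a scalar. By \eqref{eq:fund}, the eigenvalues of $h_S$ span an interval of length $d+1$ on a copy of $\Delta^{\mathrm{ev}}$, and of length $d$ on a copy of $\Delta^{\mathrm{odd}}$. Both statements follow.
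\end{proof}

We will use three standard facts.

\begin{enumerate}[label=(\alph*)]
\item\label{fact:dec} Let $\nu\colon\wt Z\to Z$ be a projective resolution of a projective variety of dimension $e$. By the decomposition theorem \cite{Sai}, $\IC_Z$ is a direct summand of $R\nu_*\QQ[e]$, compatibly with Hodge structures, and its complement is supported on a proper closed subset. The splitting can be chosen equivariant for a finite group. The complement of $IH^e(Z)$ in $H^e(\wt Z)$ vanishes on a dense open subset, so it has no part of type $(e,0)$ or $(0,e)$.
\item\label{fact:corr} Let $V$ be smooth projective and let $f\colon V\to T$ be a morphism. A cycle of dimension $\dim V$ on $V\times_TV$ defines an endomorphism of $Rf_*\QQ$. This is compatible with restriction to open subsets of $T$, and it induces the usual action of the cycle on $H^\bullet(V)$ \cite{CH}.
\item\label{fact:FK} The Euler characteristic of a perverse sheaf on an abelian variety is the sum of the degrees of the Gauss maps of the components of its characteristic cycle, counted with their positive multiplicities \cite{FK}. In particular it is positive when the support is an irreducible ample divisor, since the Gauss map of such a divisor is dominant.
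\end{enumerate}

\section{Theta divisors of Prym varieties and their cyclic covers}

The generality assumption in Theorem~\ref{thm:clifford} is that $|K_C\otimes\eta|$ has no base point and maps $C$ birationally onto its image in $\PP^{g-2}$.

This does hold for a general curve of genus $g\geq4$. A base point forces $\eta\cong\cO(p-p')$, so that $C$ is hyperelliptic. Suppose that $C$ is not hyperelliptic and that two points $p_1\neq p_2$ have the same image. Then $\eta(p_1+p_2)\cong\cO(p_3+p_4)$, and $2p_1+2p_2$ and $2p_3+2p_4$ are fibres of a map $C\to\PP^1$ of degree $4$. Such maps depend on at most $2g+1\leq3g-3$ parameters, so a general curve has finitely many of them.

Let $\Theta\subset\Pic^n(C')$ be the divisor of effective classes, and put $\Theta_r=\Theta\cap P_r$. For a line bundle $M$ on $C'$ and a point $x\in C'$ we abbreviate
\[
M+x:=M(x-\iota x).
\]
Thus $M+x+\iota x=M$. We recall the following from \cite{Mum} and \cite[Chapter~12]{BL}. The operation $M\mapsto M+x$ exchanges the two components of each fibre of $\Nm$. The restriction of $\cO(\Theta)$ to each component is twice a principal polarization. Its degree on the curve $x\mapsto M+x$ is $4g-4=2n$. Finally, $M\otimes\iota^*M\cong K_{C'}$ whenever $\Nm M$ is $K_C$ or $K_C\otimes\eta$.

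\begin{lemma}\label{lem:irr}
Each $\Theta_r$ is a reduced and irreducible divisor in $P_r$. Let $p_1+\dots+p_n$ be a general member of $|K_C\otimes\eta|$, and let $D$ be any of its $2^n$ lifts to $C'$. Then $h^0(D)=1$. Moreover, the variety of pairs $(D,x)$ with $\cO(D)\in\Theta_r$ and $x\in D$ is irreducible.
\end{lemma}
\begin{proof}
Let $\Sigma_r$ be the variety of effective divisors $D$ with $\cO(D)\in P_r$. The union $\Sigma_0\sqcup\Sigma_1$ is finite and flat over $|K_C\otimes\eta|$. The monodromy group of the $2n$ points of $C'$ above a general hyperplane section is a group of signed permutations of $n$ letters.

A general tangent hyperplane provides a reflection in a root $e_s\pm e_t$. The triples $(x,y,\Pi)$, where $x,y\in C'$ have distinct images lying on the hyperplane $\Pi$, form an irreducible variety. So the monodromy is transitive on these roots, and it contains the Weyl group of type $D_n$. This group has two orbits on the lifts $D$, and also two orbits on the pairs $(D,x)$. These orbits correspond to $\Sigma_0$ and $\Sigma_1$, which proves the irreducibility statements.

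Consider the evaluation at $p_1,\dots,p_n$. The image $W\subset\CC^n$ of $H^0(K_C)$ has dimension $g$, because $h^0(\eta)=0$. The image $W'\subset\CC^n$ of $H^0(K_C\otimes\eta)$ has dimension $g-2$. All Pl\"ucker coordinates of $W'$ are nonzero, by the general position theorem. The lifts $D$ correspond to vectors of signs $\epsilon\in\{\pm1\}^n$, and Riemann--Roch shows that $h^0(D)=1$ if and only if $W\oplus\epsilon W'=\CC^n$.

By Laplace expansion the corresponding determinant is
\[
\sum_{|J|=g-2}a_J\prod_{s\in J}\epsilon_s,
\]
and some $a_J$ is nonzero. No two of the sets $J$ are complementary. Hence the monomials in this sum are linearly independent on the sign vectors of either parity. So each $\Sigma_r$ contains a divisor with $h^0=1$, and by irreducibility its general member has this property.

Finally, suppose that $H^0(M)=\CC s$. The tangent hyperplane to $\Theta$ at $M$ is defined by the form $s\cdot\iota^*s$. This form comes from $H^0(K_C\otimes\eta)$, which is the cotangent space of $P_r$. So $\Theta_r$ is smooth at $M$, and in particular it is reduced.
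\end{proof}

Let $U\subset\Theta_1$ be the smooth dense open subset where $h^0=1$. We write $D_M$ for the divisor of $M\in U$. Define the addition map
\[
\alpha\colon C'\times P_1\to P_0,\qquad \alpha(x,M)=\alpha_M(x)=M+x.
\]

\begin{lemma}\label{lem:add}
\begin{enumerate}[label=(\roman*)]
\item Let $M=\cO(D)$ satisfy $h^0(M)=1$ and $M\otimes\iota^*M\cong K_{C'}$. Then $M+x\in\Theta$ if and only if $\iota x\in D$.
\item Let $M\in\Theta_1$ be general. For every $y\in C'$ there are only finitely many $x$ with $M+x+y\in\Theta$.
\item The map $\alpha\colon C'\times\Theta_1\to P_0$ has degree $2n$. It is finite outside a closed subset $B\subset P_0$ of dimension at most $g-4$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $\iota x\in D$, then $M+x$ is effective. Otherwise $x$ is not a base point of $K_{C'}\otimes M^{-1}=\cO(\iota D)$. Then $h^0(M(x))=1$, and its section does not vanish at $\iota x$.

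(ii) Suppose that $M+x+y\in\Theta$ for all $x$. Take $x=\iota z$ with $z\in D_M$. The divisor $D_M-z+\iota z$ has $h^0=1$ by Lemma~\ref{lem:irr}. By (i), it contains $\iota y$. But these $n$ divisors have no common point.

(iii) The fibre over $N$ is $\{x: N+\iota x\in\Theta\}$, which gives the degree. This fibre is either finite or all of $C'$; let $B$ be the locus where it is all of $C'$. By (ii), $B+C'$ is a proper closed subset of $\Theta_1$. For every irreducible closed subset $B_0\subsetneq P_0$ we have
\begin{equation}\label{eq:dim}
\dim(B_0+C')=\dim B_0+1,
\end{equation}
because the Abel--Prym curve generates $P$. The bound on $\dim B$ follows.
\end{proof}

Let $I\subset C'\times U$ be the divisor $\{\iota x\in D_M\}$. It is irreducible, and it has degree $n$ over $U$. Lemma~\ref{lem:add}(i) and a comparison of degrees give
\begin{equation}\label{eq:double}
\alpha^*\Theta_0=2I\qquad\text{on }C'\times U.
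\end{equation}

\begin{proposition}\label{prop:N}
For a suitable numbering of $P_0,P_1$, there is a line bundle $\cN$ on $P_0$, in the class of the principal polarization, such that
\[
\alpha_M^*\cN\cong L\otimes\iota^*M\qquad\text{for all }M\in P_1 .
\]
The bundle $\cN^2(-\Theta_0)$ has order $2$, and $\iota^*\cN\cong\cN^{-1}(\Theta_0)$.
\end{proposition}
\begin{proof}
The map $\alpha_M^*\colon\Pic^0(P_0)\to\Pic^0(C')$ is dual to $1-\iota\colon\Pic^0(C')\to P$. The kernel of $1-\iota$ is the pull-back of $\Pic^0(C)$, which is connected. So $\alpha_M^*$ is injective, and its image is $P$.

Choose $\cN_0$ with $\cN_0^2\cong\cO(\Theta_0)$, and consider the morphism
\[
P_1\to\Pic^0(C'),\qquad M\mapsto\alpha_M^*\cN_0\otimes\iota^*M^{-1}.
\]
By \eqref{eq:double} it takes $2$-torsion values on $U$. It is therefore constant on the ample divisor $\Theta_1$, and hence constant on $P_1$. Call its value $\varepsilon$.

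To locate $\varepsilon$, recall from \cite{Mum} that $\Theta$ cuts out a divisor $2\Xi$ on one component of $\Nm^{-1}(K_C)$. A general $M_0$ in the other component has $h^0(M_0)=1$ and a reduced divisor. By Lemma~\ref{lem:add}(i), the pull-back of $\cO(\Xi)$ under $x\mapsto M_0+x$ is $\iota^*M_0$. After a translation, $\cO(\Xi)$ is algebraically equivalent to $\cN_0$. Hence
\[
\varepsilon\in\iota^*(M_0\otimes M^{-1})\otimes P\qquad\text{for }M\in P_1.
\]
This coset is a component of $\Nm^{-1}(\eta)$, and exchanging $P_0$ with $P_1$ replaces it by the other component. We choose the numbering for which it contains $L$. Twisting $\cN_0$ by an element of $\Pic^0(P_0)$ then gives $\cN$.

The last two assertions are checked after applying $\alpha_M^*$, which is injective on $\Pic^0(P_0)$. We have $\alpha_M^*\cO(\Theta_0)\cong\iota^*M^2$, so $\cN^2(-\Theta_0)$ pulls back to $L^2$. Since $n$ is even, $\iota$ preserves $P_0$ and $P_1$. Both $\iota^*\cN$ and $\cN^{-1}(\Theta_0)$ pull back to $L^{-1}\otimes\iota^*M$.
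\end{proof}

Let $\theta$ be an equation of $\Theta_0$, and fix an isomorphism $\cN^4\cong\cO(2\Theta_0)$. By the seesaw principle there is a line bundle $\cM$ on $U$ such that
\[
L\boxtimes\cM\cong\alpha^*\cN(-I)\subset\alpha^*\cN .
\]
For $\ell\in L_x$ and $m\in\cM_M$, write $\ell\cdot m\in\cN_{M+x}$ for the image of $\ell\otimes m$. By \eqref{eq:double} there is a trivialization of $\cM^4$ for which $(\ell\cdot m)^4=\ell^4m^4\theta^2$.

\begin{definition}
Let $X$ be the normalization of $\{w\in\cN:w^4=\theta^2\}$. Let $Y$ be the normalization of $\Theta_1$ in the $\mu$-torsor $\{m\in\cM:m^4=1\}$ over $U$. Let
\[
\varphi\colon\wt C\times Y\to X,\qquad(\ell,m)\mapsto\ell\cdot m.
\]
\end{definition}

The map $\varphi$ is a morphism, since its source is normal and $X$ is finite over $P_0$. It has degree $8n$, and $\varphi(\zeta\ell,\zeta'm)=\zeta\zeta'\varphi(\ell,m)$. The quotient $X/\pm1$ is the connected \'etale double cover of $P_0$ defined by $\cN^2(-\Theta_0)$.

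\begin{lemma}\label{lem:small}
The direct image of $\IC_{\wt C\times Y}$ on $P_0$ is the intermediate extension of a local system on a dense open subset.
\end{lemma}
\begin{proof}
The direct image is self-dual. So it suffices to show that, at a general point $N$ of an irreducible closed subset $B_0\subsetneq P_0$ of dimension $e$, its stalk is concentrated in degrees $<-e$. This is clear where the map is finite. We may thus assume $B_0\subset B$, so that $e\leq g-4$ and the fibre $F$ over $N$ is a curve.

Let $\mathcal H^t$ be a cohomology sheaf of $\IC_{\wt C\times Y}$. It contributes to the stalk through $H^\bullet(F,\mathcal H^t)$, in degrees at most $t+2$. If $t=1-g$, then $t+2<-e$. If $t>1-g$, the support of $\mathcal H^t$ has the form $\wt C\times Z$ and has dimension $<-t$. There are two cases in which it meets $F$.

If the intersection is finite, then the support has dimension at least $e$, and $\mathcal H^t$ contributes only in degree $t<-e$. If the intersection contains a curve, then the image of $Z$ in $\Theta_1$ contains $B_0+C'$. By \eqref{eq:dim} the support then has dimension at least $e+2$, so that $t+2<-e$.
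\end{proof}

\section{Proof of Theorem \ref{thm:clifford}}

The following identity will give the Clifford relation.

\begin{lemma}\label{lem:residue}
Let $x,y\in C'$ with $y\neq\iota x$, and assume that $M$ and $M'=M+x+y$ both lie in $U$. Let $\ell,k\in\wt C$ lie over $x,y$ respectively, and let $m\in\cM_M$ and $m'\in\cM_{M'}$. Then
\[
(\ell\cdot m)\otimes(b\ell\cdot m')=(bk\cdot m')\otimes(k\cdot m)\qquad\text{in }\cN_{M+x}\otimes\cN_{M+y}.
\]
\end{lemma}
\begin{proof}
The statement makes sense because $M+x=M'+\iota y$ and $M+y=M'+\iota x$.

Fix $M$, and for the moment let $(x,y)$ be an arbitrary point of $C'\times C'$. Put $M'=M+x+y$, which need not be effective, and set
\[
E=\iota^*M\otimes M'\cong K_{C'}(x+y-\iota x-\iota y).
\]
Proposition~\ref{prop:N} gives isomorphisms $\lambda\colon\alpha_M^*\cN\cong L\otimes\iota^*M$ and $\lambda'\colon\alpha_{M'}^*\cN\cong L\otimes\iota^*M'$, each unique up to a scalar.

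Using $\lambda$ at $x$, $\lambda'$ at $\iota x$, and $\beta$, we identify $\cN_{M+x}\otimes\cN_{M+y}$ with the fibre $E_x$. Using $\lambda$ at $y$, $\lambda'$ at $\iota y$, and $\beta$, we identify the same line with $E_y$. The resulting isomorphism $\tau\colon E_x\to E_y$ does not depend on the scalars. It is therefore regular on all of $C'\times C'$. It is the identity when $x=y$.

For $y\neq x,\iota x$, the residues at $x$ and $y$ trivialize $E_x$ and $E_y$. In these trivializations $\tau$ becomes an invertible function $f(x,y)$. Near a point of the diagonal, choose a local coordinate $z$. Then
\[
\frac{dz}{(z-z(x))(z-z(y))}
\]
is a local frame of $E$, and its two residues are opposite. So $f$ extends across the diagonal, where it takes the value $-1$. The divisor of $f$ is thus a multiple of the graph of $\iota$. Being principal, it must be zero. Hence $f\equiv-1$.

Now assume $M'\in U$. By the definition of the product, there are sections $s\in H^0(M)$ and $s'\in H^0(M')$ such that, for every $t\in C'$ and $\ell_0\in L_t$,
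\[
\lambda(\ell_0\cdot m)=\ell_0\otimes s(\iota t),\qquad\lambda'(\ell_0\cdot m')=\ell_0\otimes s'(\iota t).
\]
Put $\omega=\iota^*s\otimes s'\in H^0(E)$. The left-hand side of the lemma corresponds to $\omega(x)\in E_x$, and the right-hand side to $\omega(y)\in E_y$. So we must show that $\tau(\omega(x))=\omega(y)$. This is clear if $x=y$. Otherwise it says that $-\Res_x\omega=\Res_y\omega$, which is the residue theorem.
\end{proof}

Choose a $\mu$-equivariant projective resolution $\wt Y\to Y$, and put $V=\wt C\times\wt Y$. Let $Q\subset V\times V$ be the union of the components of $V\times_XV$ that dominate $X$. We have
\[
Q=Q_0+R,
\]
where $Q_0$ is the sum of the graphs of the four automorphisms $(\zeta,\zeta^{-1})$. On the components of $R$ the two points of $C'$ are generically distinct. Set
\[
R'=\bigl\{(\ell,k,m,m'):((\ell,m),(bk,m'))\in R\bigr\}\subset\wt C\times\wt C\times\wt Y\times\wt Y.
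\]

\begin{proposition}\label{prop:sym}
The cycle $R'$ is invariant under the exchange of $\ell$ and $k$.
\end{proposition}
\begin{proof}
Let $(\ell,k,m,m')$ be a general point of a component of $R'$, lying over $(x,y,M,M')$. Then $M$ and $M'$ are general in $\Theta_1$, we have $M'=M+x+y$ with $y\neq\iota x$, and $\ell\cdot m=bk\cdot m'\neq0$. Lemma~\ref{lem:residue} gives $k\cdot m=b\ell\cdot m'$.

By Lemma~\ref{lem:add}(ii), the projection of our component to $(y,M)\in C'\times\Theta_1$ is generically finite. It is dominant, since source and target both have dimension $g-1$. So $M+y$ is a general point of $P_0$. It follows that $((k,m),(b\ell,m'))$ lies on $Q$. It does not lie on $Q_0$, because $y\neq\iota x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clifford}]
For $t\in\ZZ$ put $S_t^+=IH^{d+1+t}(X)_\chi$ and $S_t^-=IH^{d+t}(Y)_\chi$. By Lemma~\ref{lem:small}, pull-back and trace along $\varphi$ extend uniquely from a dense open subset of $P_0$. The $\chi$-part of $H^\bullet(\wt C)$ is $H$, so we obtain maps
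\[
\varphi^*\colon S_t^+\to H\otimes S_t^-,\qquad\varphi_*\colon H\otimes S_t^-\to S_t^+.
\]
They respect the Hodge decompositions, and $\varphi_*\varphi^*=8n$. For $u,v\in H$ define
\[
c_v=\tfrac14\varphi_*(v\otimes\,\cdot\,)\colon S_t^-\to S_t^+,\qquad
c'_u=(q(u,\cdot)\otimes1)\circ\varphi^*\colon S_t^+\to S_t^-.
\]

\emph{Step 1: the relation on $S_t^-$.}
Use \ref{fact:dec} to regard $IH^\bullet(Y)$ as a direct summand of $H^\bullet(\wt Y)$, with projection $\pi$. By \ref{fact:corr}, the operator $(1\otimes\pi)\circ Q_*$ on $H\otimes S^-_t$ comes from an endomorphism of the complex in Lemma~\ref{lem:small}. This endomorphism agrees with $\varphi^*\varphi_*$ over a dense open subset, and hence everywhere. The cycle $Q_0$ acts on $H\otimes S_t^-$ by $4$. Therefore
\begin{equation}\label{eq:gamma}
c'_uc_v=q(u,v)+\pi\circ\gamma(u,v).
\end{equation}
Here $\gamma(u,v)$ is the operator on $H^\bullet(\wt Y)_\chi$ given, up to a sign independent of $u$ and $v$, by
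\[
s\mapsto\tfrac14\,\mathrm{pr}_{4*}\bigl([R']\cup\mathrm{pr}_2^*u\cup\mathrm{pr}_1^*v\cup\mathrm{pr}_3^*s\bigr).
\]
The classes $u$ and $v$ have odd degree. So Proposition~\ref{prop:sym} shows that $\gamma(u,v)=-\gamma(v,u)$. Thus $c'_vc_v=q(v,v)$ on $S_t^-$.

\emph{Step 2: the relation on $S_t^+$.}
The operator $\frac1{8n}\varphi^*\varphi_*$ is a projector of rank $\dim S_t^+$. Computing its trace in an orthonormal basis $e_1,\dots,e_{2n}$ of $H$ gives
\[
\dim S_t^+=\frac1{2n}\sum_{s=1}^{2n}\tr(c'_{e_s}c_{e_s})=\dim S_t^-.
\]
If $q(v,v)\neq0$, the injective map $c_v$ is therefore bijective, and $c_vc'_v=q(v,v)$. By continuity this holds for all $v$. So $S_t^+\oplus S_t^-$ is a graded Clifford module.

\emph{Step 3: multiplicities.}
The eigenvalues of $h$ on $S_t^-$ have absolute value at most $(d-|t|)/2$. By Lemma~\ref{lem:level}, we have $S_t^\pm=0$ for $t\neq0$, and
\begin{equation}\label{eq:mult}
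S^+\cong(\Delta^{\mathrm{ev}})^{\oplus e},\qquad S^-\cong(\Delta^{\mathrm{odd}})^{\oplus e},\qquad h=h_H\ \text{ on }S^\pm.
\end{equation}
In particular $\dim S^-$ is the Euler characteristic of the $\chi$-part of the direct image of $\IC_Y$ on $P_1$. This perverse sheaf has support $\Theta_1$, so $e\geq1$ by \ref{fact:FK}.

On the other hand $e=h^{g-1,0}(S^+)$. A holomorphic top form in this eigenspace can be written $\sigma\,w\,\Omega$. Here $\Omega$ is the invariant volume form of $P_0$, and $\sigma$ is a rational section of $\cN^{-1}$ that is regular outside $\Theta_0$. Since $|w|^2=|\theta|$ locally, square integrability allows $\sigma$ at most a simple pole along $\Theta_0$. The bundle $\cN^{-1}(\Theta_0)$ is a principal polarization, so $e\leq1$.

This proves (i), and (ii) follows from the eigenvalues of $h_H$ on $\bigwedge^kH^{1,0}$. For (iii), note that the eigenspaces of the characters $1$ and $\chi^2$ make up the cohomology of the abelian variety $X/\pm1$.
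\end{proof}

\section{Applications}

We now prove Theorem~\ref{thm:hodge}, and we assume from here on that the cover is Hodge generic.

\begin{remark}\label{rmk:generic}
Consider the covers for which two standard generators $a_1,a_2$ of $\pi_1(C)$ map to $i,j$, while $a_3,\dots,a_g,b_1,\dots,b_g$ map to $1$. This homomorphism factors through a free group of rank $g$ and kills one of its free generators. For such covers with $g\geq3$, Grunewald, Larsen, Lubotzky and Malestein \cite{GLLM} prove that the monodromy on each rational isotypic part of $H^1(\wt C,\QQ)$ is an arithmetic subgroup of the group of isometries of reduced norm one. It is therefore Zariski dense in $\SO(H)$ and in $\Sp(H^1(P))$. The Hodge group of a very general fibre contains the connected monodromy group, so a very general cover in this family is Hodge generic. By \cite{Edm}, free actions of a metacyclic group on a surface are classified by their class in the second homology of the group. This homology group vanishes for the quaternion group, so there is no other family.
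\end{remark}

We call a complex cohomology class \emph{algebraic} if it is a complex linear combination of cycle classes. A rational class with this property is a rational combination of cycle classes. We may assume that $\wt X$ is $\mu$-equivariant. Let $G$ be the group of complex points of the Hodge group of $H^\bullet(\wt C)\oplus H^\bullet(\wt X)\oplus H^\bullet(\wt Y)$.

\begin{lemma}\label{lem:group}
The group $G$ acts on $H^1(P)\oplus H\oplus S^+\oplus S^-$ through a surjection onto $\Sp(H^1(P))\times\Spin(H)$.
\end{lemma}
\begin{proof}
The group $G$ is generated by the $\mathrm{Aut}(\CC)$-conjugates of the one-parameter subgroup with generator $2h$. The spaces $H$ and $S^\pm$, and the Clifford action, are defined over $\QQ(\sqrt{-1})$. By \eqref{eq:mult} and its complex conjugate, each of these one-parameter subgroups acts on $H\oplus S^+\oplus S^-$ through $\Spin(H)$. By assumption $G$ surjects onto $\SO(H)$ and onto $\Sp(H^1(P))$. These two groups have non-isomorphic simple Lie algebras, so Goursat's lemma concludes the proof.
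\end{proof}

\begin{proposition}\label{prop:proj}
The projectors of $H^\bullet(\wt Y)$ onto $S^-$ and of $H^\bullet(\wt X)$ onto $S^+$ are algebraic. Clifford multiplication is algebraic.
\end{proposition}
\begin{proof}
Write $H^d(\wt Y)_\chi=S^-\oplus J$. By \ref{fact:dec}, the eigenvalues of $h$ on $J$ have absolute value at most $d/2-1$.

The kernel of $\Spin(H)\to\SO(H)$ acts by $-1$ on $H^{\otimes r}\otimes S^-$. So the highest weight of each irreducible constituent of this space involves a half-spin weight. By \eqref{eq:fund}, $h$ has an eigenvalue at least $d/2$ on each constituent. Consequently there is no nonzero $G$-equivariant map between $J$ and $H^{\otimes r}\otimes S^-$, in either direction. It follows that the operators $\gamma(u,v)$ preserve both $S^-$ and $J$.

Antisymmetrizing the product $\gamma(u_1,u_2)\cdots\gamma(u_{2d-1},u_{2d})$ gives an algebraic, hence $G$-equivariant, map
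\[
\Gamma\colon\textstyle\bigwedge^{2d}H\to\End\bigl(H^\bullet(\wt Y)_\chi\bigr).
\]
If all $u_s$ lie in $H^{1,0}$, then $\Gamma(u_1\wedge\dots\wedge u_{2d})$ raises the eigenvalue of $h$ by $d$. It therefore vanishes on $J$, and on $H^t(\wt Y)_\chi$ for every $t\neq d$. Since $2d=n-2$, the representation $\bigwedge^{2d}H$ of $G$ is irreducible. Hence the whole image of $\Gamma$ vanishes on these spaces.

On $S^-$, formula \eqref{eq:gamma} shows that $\Gamma$ is Clifford multiplication. A product of $2d$ orthonormal vectors has square $(-1)^d$ in the Clifford algebra. For $T\subset\{1,\dots,2n\}$ let $e_T$ be the exterior product of the $e_s$ with $s\in T$. Then
\[
\pi^-=(-1)^d\binom{2n}{2d}^{-1}\sum_{|T|=2d}\Gamma(e_T)^2
\]
is the projector onto $S^-$. It is algebraic, because the sum is a contraction with a power of the algebraic tensor $q^{-1}\in H\otimes H$.

Let $\Phi$ be the closure of the graph of the rational map $\wt C\times\wt Y\dashrightarrow\wt X$. On the complement of $S^+$ in $H^{d+1}(\wt X)_\chi$, the eigenvalues of $h$ are at most $(d-1)/2$. The argument above shows that $\Phi_*$ maps $H\otimes S^-$ into $S^+$, and that $(1\otimes\pi^-)\circ\Phi^*$ kills this complement. Between $H\otimes S^-$ and $S^+$ these two maps are $\varphi_*$ and $\varphi^*$, by Lemma~\ref{lem:small}. So Clifford multiplication is algebraic, and so is the projector $\frac1{8n}\Phi_*\circ(1\otimes\pi^-)\circ\Phi^*$ onto $S^+$.
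\end{proof}

Thus $H^1(P)$, $H$, $S^+$ and $S^-$ are the realizations of homological motives with complex coefficients. We omit Tate twists in what follows.

\begin{proposition}\label{prop:inv}
Every $G$-invariant element of a tensor product of copies of $H^1(P)$, $H$, $S^\pm$ and their duals is algebraic.
\end{proposition}
\begin{proof}
By the Clifford relation, $S^-$ is an algebraic direct summand of $H\otimes S^+$. So we may discard it. The motives $H^1(P)$ and $H$ are self-dual, by the polarization and by $q$.

The dual of $S^+$ is $\overline{S^+}$. The isomorphism $\iota^*\cN\cong\cN^{-1}(\Theta_0)$ of Proposition~\ref{prop:N}, suitably scaled, gives an automorphism $w\mapsto\theta/w$ of $X$ which inverts $\mu$. Its graph and the transpose give algebraic maps between $S^+$ and $\overline{S^+}$. These maps are mutually inverse on holomorphic forms, and hence everywhere by irreducibility. So $S^+$ is self-dual as a motive.

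By Lemma~\ref{lem:group} we can treat the symplectic and spin factors separately. The invariants of the symplectic group are generated by the polarization.

A tensor product with an odd number of factors $S^+$ has no $\Spin(H)$-invariants. Otherwise we group these factors in pairs. Clifford multiplication is an algebraic isomorphism $\bigwedge^\bullet H\to\End(S^+\oplus S^-)$. Its inverse is given by traces against Clifford products, so it is algebraic as well. Hence $S^+\otimes S^+$ is an algebraic direct summand of $\bigwedge^\bullet H$.

We are reduced to the $\SO(H)$-invariants in tensor powers of $H$. These are generated by $q$ and the volume form. The volume form is algebraic, since it is a nonzero multiple of the trace of $\bigwedge^{2n}H$ acting on $S^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hodge}]
(i) Pull-back and push-forward along $\wt X\to P_0$ give an algebraic projector onto $H^\bullet(P)$. Add to it the projector onto $S^+$ and its complex conjugate. The sum is rational, and its image is $IH^\bullet(X)$ by Theorem~\ref{thm:clifford}(iii). The Hodge group is given by Lemma~\ref{lem:group}, since $\Spin(H)$ acts faithfully on $H\oplus S^+$.

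(ii) As a motive, $IH^\bullet(A^a\times X^b)$ is a sum of direct summands of the tensor products considered in Proposition~\ref{prop:inv}. That proposition applies, since Hodge classes are $G$-invariant.

(iii) Let $W$ be an irreducible $G$-constituent of the given sub-Hodge structure, and let $r/2$ be the largest eigenvalue of $h$ on $W$. Then $r=k-2c'$ for some integer $c'\geq c$.

Write the highest weight of $W$ as a sum of fundamental weights. This exhibits $W$ as a quotient of a tensor product $T$ of copies of $H^1(P)$, $H$, $S^+$ and $S^-$, on which the largest eigenvalue of $h$ is again $r/2$. These four spaces lie in the middle cohomology of $\wt C$, $\wt C$, $\wt X$ and $\wt Y$ respectively. By \eqref{eq:fund}, the largest eigenvalue of $h$ on each is half the dimension of that variety. So $T\subset H^r(Z')$, where $Z'$ is a smooth projective variety of dimension $r$.

Put $Z=A^a\times\wt X^b$. By Proposition~\ref{prop:inv}, the map $T\to W\subset H^k(Z)$ is induced by a cycle of codimension $r+c'$ on $Z'\times Z$. This cycle has dimension $\dim Z-c'$, and $W$ is supported on its projection to $Z$.

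(iv) Suppose that $IH^{g-1}(X,\QQ)$ lies in the tensor category generated by an abelian variety $A'$. We may assume that $A$ is a factor of $A'$. The complexified Hodge group of $A'$ then surjects onto the simply connected group $\Spin(H)$, and so has it as a direct factor.

The eigenvalues of $h$ on $H^1(A')$ differ by at most $1$. The same is therefore true for $h_H$ on each irreducible $\Spin(H)$-constituent of $H^1(A')$. Since $d\geq2$, it follows from \eqref{eq:fund} that each such constituent is trivial or isomorphic to $H$. So the kernel of $\Spin(H)\to\SO(H)$ acts trivially on all tensor constructions in $H^1(A')$. But it acts by $-1$ on $S^+$, which is a contradiction.
\end{proof}

\end{document}
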